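\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{que}[thm]{Question}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{nt}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}

\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Non-rigid conic bundles with large discriminant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\to S$ be a standard conic bundle over a rational surface, with discriminant curve $\Delta$. Sarkisov proved that $X$ is \emph{birationally rigid} if $4K_S+\Delta$ is effective, and Corti conjectured that $4$ can be replaced by $3$. We construct two families of counterexamples, in which even $10K_S+3\Delta$ is effective. They are birational (a) to del Pezzo fibrations of degree $1$ and (b) to terminal $\QQ$-factorial Fano $3$-folds of Picard rank $1$. In the first family $3K_S+\Delta$ is nef and big. The best constant in Sarkisov's theorem therefore lies between $10/3$ and $4$. We do not determine it.
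\end{abstract}
\maketitle

\section{Introduction}

How much of the birational geometry of a conic bundle can be read off from its discriminant curve? Let $\pi\colon X\to S$ be a standard conic bundle over a rational surface, and let $\Delta\subset S$ be the curve over which the fibres are singular. The general expectation is that a large $\Delta$ leaves $X$ with few other fibrations. A convenient measure of the size of $\Delta$ is the \emph{effective threshold}
\[
\tau(X/S)=\sup\{t\geq 0 \mid tK_S+\Delta \text{ is pseudo-effective}\}.
\]

The Minimal Model Program turns a uniruled $3$-fold into a Mori fibre space: a conic bundle, a del Pezzo fibration, or a Fano $3$-fold of Picard rank $1$. The Mori fibre space $X/S$ is \emph{birationally rigid} if all Mori fibre spaces birational to $X$ are square birational to $X/S$ \cite{Co95,Co00}. In particular, a birationally rigid conic bundle has no model of the second or third kind.

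Two values of the threshold are understood. Sarkisov showed that $X/S$ is birationally rigid when $|4K_S+\Delta|\neq\emptyset$ \cite{Sa80,Sa82}, and the same holds whenever $\tau\geq 4$ (see \cite[Section 4]{Co00}). Cavenaghi, Katzarkov, Pomerleano and Zhang recently proved Shokurov's conjecture that $X$ is irrational when $|2K_S+\Delta|\neq\emptyset$ \cite{CKPZ}. Between these two values, Corti proposed that $3K_S+\Delta$ should govern rigidity \cite[Section 4]{Co00}. For $S=\PP^2$, this would lower the bound on $\deg\Delta$ from $12$ to $9$. Brown, Corti and Zucconi study links from conic bundles over $\PP^2$ by playing the $2$-ray game on scrolls \cite{BCZ}, and \cite{Pr18} surveys the subject.

In this paper, we show that rigidity can fail when $\tau$ is strictly greater than $3$.

\begin{thm}\label{main}
There are standard conic bundles $X_1\to S_1$ and $X_2\to S_2$ over rational surfaces with the following properties. In both cases $3K_S+\Delta$ is effective and big, $|10K_S+3\Delta|\neq\emptyset$ and $\tau=10/3$. Moreover:
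\begin{enumerate}[1.]
\item $X_1$ is birational to a Mori fibre space over $\PP^1$ whose general fibre is a del Pezzo surface of degree $1$. The surface $S_1$ is the blowup of $\PP^2$ in seven points, and $3K_{S_1}+\Delta$ is the pullback of a line.
\item $X_2$ is birational to a terminal $\QQ$-factorial Fano $3$-fold $Z$ with $\rho(Z)=1$ and $-K_Z^3=2/3$.
\end{enumerate}
In particular, neither conic bundle is birationally rigid.
\end{thm}

Both examples have an equation of the form
\begin{equation}\label{det}
\det\begin{pmatrix} y_1^2&a_1&b_1\\ y_2^2&a_2&b_2\\ y_3^2&a_3&b_3\end{pmatrix}=0,
\end{equation}
where the $y_i$ are fibre coordinates and the $a_i,b_i$ are forms on a weighted projective plane. We introduce two variables $t_0,t_1$ that express the first column in terms of the other two. This replaces \eqref{det} by the complete intersection
\[
Y=\{y_i^2=a_it_0+b_it_1,\quad i=1,2,3\}
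\]
in a toric variety of Picard rank $2$. The $3$-fold $Y$ is a bidouble cover of a scroll, in the sense of \cite{Ca84,Pa91}. For suitable degrees it is a terminal Fano $3$-fold of Picard rank $2$, and its second extremal ray gives the new Mori fibre space.

In the first example, $Y$ is a Mori fibre space over $\PP^2$ whose discriminant has degree $10$ and seven triple points. For Fano $3$-folds with singularities of the same index, this degree cannot be improved.

\begin{pro}\label{bound}
Let $Y\to\PP^2$ be a $3$-dimensional Mori fibre space with $-K_Y$ ample and $2K_Y$ Cartier. Then its discriminant curve has degree at most $10$.
\end{pro}

Proposition~\ref{bound} falls well short of a rigidity criterion, and we leave the following question open. Our examples also say nothing about standard conic bundles whose base is $\PP^2$ itself.

\begin{que}
Is every standard conic bundle with $\tau>10/3$ birationally rigid?
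\end{que}

\subsection*{Outline of the paper}
Section~\ref{prelim} recalls how to obtain a standard conic bundle from a diagonal conic. Section~\ref{covers} introduces the $3$-folds $Y$ and describes their discriminant curves. Section~\ref{examples} treats the two examples in turn, which proves Theorem~\ref{main}, and ends with the proof of Proposition~\ref{bound}.

\section{Preliminary results}\label{prelim}

We work over $\CC$. We refer to \cite{KM98} for extremal contractions. The cyclic quotient singularity $\frac1r(1,-1,c)$ is terminal when $c$ is coprime to $r$ \cite{YPG}.

\subsection*{Standard conic bundles.}

\begin{dfn}
A \emph{standard conic bundle} is a flat morphism $\pi\colon X\to S$ from a smooth projective $3$-fold to a smooth projective surface whose fibres are plane conics, and such that $\rho(X)=\rho(S)+1$. Its \emph{discriminant} $\Delta$ is the reduced curve of points with singular fibre.
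\end{dfn}

The two lemmas of this section are well known, and we include proofs for convenience.

\begin{lem}\label{rank}
Let $\pi\colon Y\to S$ be a surjective morphism from a normal projective $\QQ$-factorial $3$-fold to a normal projective $\QQ$-factorial surface, with $1$-dimensional fibres. Assume that the generic fibre is a smooth conic, and that exactly one prime divisor of $Y$ lies over each irreducible curve of $S$. Then $\rho(Y)=\rho(S)+1$.
\end{lem}

\begin{proof}
The Picard group of the generic fibre is spanned over $\QQ$ by the canonical class. Hence every divisor on $Y$ is $\QQ$-linearly equivalent to a rational combination of $K_Y$ and of prime divisors that do not dominate $S$. Such a prime divisor lies over a curve $\Gamma\subset S$, and by assumption it is a rational multiple of $\pi^*\Gamma$. Finally, $K_Y$ has nonzero degree on a general fibre.
\end{proof}

\subsection*{Diagonal conics.}

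\begin{dfn}
Let $S$ be a smooth projective surface, let $\varphi_1,\varphi_2,\varphi_3\in\CC(S)^*$, and let $\Gamma\subset S$ be an irreducible curve. If the three integers $\ord_\Gamma\varphi_j$ have the same parity, then $\Gamma$ has \emph{no type}. Otherwise there is a unique $i$ such that $\ord_\Gamma\varphi_i$ differs in parity from the other two, and $\Gamma$ has \emph{type $i$}. We write $\Delta_i$ for the sum of the curves of type $i$.
\end{dfn}

\begin{lem}\label{diag}
Assume that each $\Delta_i$ is smooth, that $\Delta=\Delta_1+\Delta_2+\Delta_3$ has normal crossings, and that every component of $\Delta$ meets another component. Then the conic $\{\sum\varphi_iy_i^2=0\}$ is the generic fibre of a standard conic bundle $X\to S$ with discriminant $\Delta$.
\end{lem}

\begin{proof}
By the definition of types, there are divisors $N,M_1,M_2,M_3$ with $\dv\varphi_i=\Delta_i+2M_i+N$. Let $s_i$ be the canonical section of $\OO_S(\Delta_i)$, and use $\varphi_i$ to identify $\OO_S(\Delta_i+2M_i)$ with $\OO_S(-N)$. Then $\sum s_iy_i^2$ is a quadratic form on $\bigoplus\OO_S(M_i)$ with values in $\OO_S(-N)$. It defines a conic bundle $X\to S$ with the required generic fibre and discriminant, which is flat because the $s_i$ have no common zero.

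At any point of $S$, those $s_i$ that vanish are part of a system of local coordinates. At a singular point of $X$, differentiating in $y_i$ gives $y_i=0$ if $s_i\neq0$. Differentiating in the remaining $s_i$ then shows that the remaining $y_i$ vanish too. Hence $X$ is smooth.

Let $\Gamma$ be a component of $\Delta$, say of type $1$. It meets $\Delta_2+\Delta_3$, so $s_2s_3|_\Gamma$ has a simple zero. Thus the form $s_2y_2^2+s_3y_3^2$ is irreducible over $\CC(\Gamma)$, and Lemma~\ref{rank} applies.
\end{proof}

\section{Bidouble covers of scrolls}\label{covers}

In this section, we set up the construction and prove the statements that are common to both examples.

\subsection{The construction}

\begin{nt}\label{nt}
Let $(\lambda,\mu)\in G=(\CC^*)^2$ act on $\CC^8$ with weights
\[
\left(\begin{array}{cccccccc}
x_1&x_2&x_3&t_0&t_1&y_1&y_2&y_3\\
w_1&w_2&w_3&\varepsilon&1&m_1&m_2&m_3\\
0&0&0&2&2&1&1&1
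\end{array}\right).
\]
Let $a_i$ and $b_i$ be general forms on $\PP=\PP(w_1,w_2,w_3)$, of degrees $2m_i-\varepsilon$ and $2m_i-1$. Set $D_i=a_it_0+b_it_1$ and
\[
F_1=a_2b_3-a_3b_2,\qquad F_2=a_3b_1-a_1b_3,\qquad F_3=a_1b_2-a_2b_1,
\]
and let $C_i=\{F_i=0\}\subset\PP$. We consider two cases:
\[
\begin{array}{c||c|c|c||c|c|c}
&\PP&\varepsilon&(m_i)&(\deg a_i)&(\deg b_i)&(\deg F_i)\\
\hline
\mathrm{I}&\PP^2&1&(1,1,2)&(1,1,3)&(1,1,3)&(4,4,2)\\
\mathrm{II}&\PP(1,2,3)&0&(1,2,3)&(2,4,6)&(1,3,5)&(9,7,5)
\end{array}
\]
Let $\Omega=\{(x,t)\in\CC^3\times\CC^2\mid x\neq0,\ t\neq0\}$ and
\[
V=\{y_i^2=D_i,\ i=1,2,3\}\subset\Omega\times\CC^3,\qquad Y=V/G,\qquad T=\Omega/G .
\]
We write $A$ and $B$ for the divisor classes of weight $(1,0)$ and $(1,2)$, on $T$ or on $Y$. We also write $A$ for the class of $\OO_{\PP}(1)$ and for its pullback to any surface over $\PP$.
\end{nt}

The element $(1,-1)\in G$ acts trivially on $\Omega$ and changes the sign of each $y_i$, so $Y\to T$ is finite of degree $4$. The projection $T\to\PP$ has $1$-dimensional fibres, and so does $\pi\colon Y\to\PP$.

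In Case I, $T=\PP^2\times\PP^1$ and $B$ is the class of a fibre over $\PP^1$. In Case II, $B$ is the pullback of $\OO(1)$ under the birational morphism
\begin{equation}\label{contr}
T\to\PP(1,1,2,3),\qquad (x,t)\mapsto(t_1:x_1t_0:x_2t_0^2:x_3t_0^3),
\end{equation}
which contracts the divisor $\{t_0=0\}$ to a point. In both cases $A$ and $B$ are semiample and no curve is contracted by both, so $A+B$ is ample on $T$ and on $Y$.

Suppose that $x$ is not a common zero of the $F_i$. Then the vectors $(a_i(x))$ and $(b_i(x))$ are independent. The equations of $V$ can be solved for $t$ precisely when \eqref{det} holds. The solution is unique, and it is nonzero if and only if $y\neq0$. Hence, over the smooth points of $\PP$ outside $C_1\cap C_2\cap C_3$, the $3$-fold $Y$ is the conic bundle
\begin{equation}\label{conic}
F_1y_1^2+F_2y_2^2+F_3y_3^2=0.
\end{equation}
Its generic fibre is the diagonal conic with coefficients
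\begin{equation}\label{phi}
\varphi_i=F_i/x_1^{\deg F_i}.
\end{equation}
Since $Y$ has pure dimension $3$, each of its components dominates $\PP$. Thus $Y$ is irreducible.

\subsection{The discriminant curve}

In Case II, $\PP$ has an $A_1$ point $P_2=(0{:}1{:}0)$ and an $A_2$ point $P_3=(0{:}0{:}1)$. We use the orbifold charts $\{x_2=1\}$ and $\{x_3=1\}$ at these points.

\begin{lem}\label{curves}
\begin{enumerate}[1.]
\item On the smooth locus of $\PP$, the curves $C_i$ are smooth and pairwise transverse.
\item In Case II, the $F_i$ vanish at $P_2$, and their linear parts there are pairwise independent. At $P_3$, the form $F_1$ does not vanish, and the linear parts of $F_2$ and $F_3$ are nonzero multiples of $x_1$ and $x_2$ respectively.
\item Each $C_i$ is irreducible, and contains a smooth point of $\PP$ that lies on exactly one of the other two curves.
\end{enumerate}
\end{lem}

\begin{proof}
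Regard the $F_i$ as functions on the space of $3\times2$ matrices with rows $(a_i,b_i)$. Their zero locus is the union of the following sets.
\begin{enumerate}[(a)]
\item Exactly one $F_i$ vanishes. Its differential is then nonzero.
\item Row $i$ is zero and the matrix has rank $2$. Then $F_i\neq0$, and the other two minors cut out this set transversally.
\item The matrix has rank $1$ and no zero row. Any two of the $F_i$ cut out this set transversally.
\item The matrix has rank at most $1$ and a zero row. This set has codimension $3$.
\end{enumerate}
Let $U=\PP^2$ in Case I and $U=\{x_1\neq0\}$ in Case II. At each point of the punctured cone over $U$, evaluation maps the space of all $(a_i,b_i)$ linearly onto the space of matrices. By generic smoothness, for general forms the map from this cone to the space of matrices is transverse to (a), (b) and (c), and it misses (d). This proves 1 over $U$.

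In Case II, the restrictions to $\{x_1=0\}$ are
\[
(a_i)=(\alpha_1x_2,\ \alpha_2x_2^2,\ \alpha_3x_2^3+\gamma x_3^2),\qquad (b_i)=(0,\ \beta_2x_3,\ \beta_3x_2x_3),
\]
with general constants. On $\{x_1=0\}\smallsetminus\{P_2,P_3\}$, the forms $F_2$ and $F_3$ have no zero and $F_1$ has one simple zero. This completes the proof of 1.

At $P_2$ we have $a_i=\alpha_i\neq0$ and $b_i=0$. Let $l_i(x_1,x_3)$ be the linear part of $b_i$. Then $l_1$ is a multiple of $x_1$, and $l_2,l_3$ are general. The linear parts of the $F_i$ are nonzero multiples of the three differences $l_j/\alpha_j-l_k/\alpha_k$, which are pairwise independent. At $P_3$, the forms $a_3$ and $b_2$ are nonzero and the other four vanish. The linear parts of $a_1$ and $b_1$ are nonzero multiples of $x_2$ and $x_1$. This proves 2.

By 1 and 2, the curves $C_i$ are quasi-smooth. They are connected, hence irreducible. For $j=2,3$ the set $\{a_j=b_j=0\}$ is nonempty, and it lies in $U$ by the formulas above. Its points are of kind (b). They lie on $C_1$ and $C_3$ only when $j=2$, and on $C_1$ and $C_2$ only when $j=3$.
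\end{proof}

\subsection{The singularities of $Y$}

\begin{pro}\label{fano}
In both cases, $Y$ is a terminal $\QQ$-factorial Fano $3$-fold with $\rho(Y)=2$ and $-2K_Y\sim A+B$.
\end{pro}

\begin{proof}
\emph{Step 1: $V$ is smooth.} It is enough to show that at each point of $\Omega$, those $D_i$ that vanish have independent differentials. In Case I, this follows from Bertini's theorem.

In Case II, we may change coordinates so that $D_1=x_2t_0+x_1t_1$, which defines a smooth divisor in $\Omega$. Consider the three $G$-orbits
\[
Q_1=(P_2,\ t_0=0),\qquad Q_2=(P_3,\ t_1=0),\qquad Q_3=(P_3,\ t_0=0).
\]
The linear system of $D_2$ has base locus $Q_1\cup Q_2$, and that of $D_3$ has base locus $Q_1\cup Q_3$. So Bertini's theorem applies outside the $Q_j$. At each $Q_j$, set the two nonzero coordinates equal to $1$. The linear parts of the $D_i$ are as follows, where $\langle\cdots\rangle$ denotes a general linear combination.
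\[
\begin{array}{c|c||c|c|c}
&\text{coordinates}&D_1&D_2&D_3\\
\hline
Q_1&x_1,x_3,t_0&t_0+x_1&\langle t_0,x_1,x_3\rangle&\langle t_0,x_1,x_3\rangle\\
Q_2&x_1,x_2,t_1&x_2&\langle t_1,x_1\rangle&\text{a unit}\\
Q_3&x_1,x_2,t_0&x_1&\text{a unit}&\langle t_0,x_2\rangle
\end{array}
\]
The linear forms in each row are independent. Hence $V$ is smooth, and $Y$ has quotient singularities. In particular, $Y$ is $\QQ$-factorial.

\emph{Step 2: $Y$ is terminal.} Let $(\lambda,\mu)\neq(1,1)$ fix a point of $V$. If the point lies over the smooth locus of $\PP$, then $\lambda=1$, $\mu=-1$ and $y=0$. By Step 1 the $y_i$ are local orbifold coordinates, so $Y$ has a point of type $\frac12(1,1,1)$. It remains to treat the fibres over $P_2$ and $P_3$ in Case II.

Over $P_2$ we have $D_i=\alpha_it_0$. If $t_0\neq0$, then all the $y_i$ are nonzero and the stabiliser is trivial. If $t_0=0$, the point lies over $Q_1$ and its stabiliser is $\{\mu^4=1,\ \lambda=\mu^2\}$. This acts on the local coordinate $y_i$ by $\mu^{2i+1}$, giving a point of type $\frac14(3,1,3)$.

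Over $P_3$, the forms $D_2$ and $D_3$ are nonzero multiples of $t_1$ and $t_0$. Thus $y\neq0$, which excludes $\lambda=1$. So $\lambda$ has order $3$, and $t_0t_1=0$. Over $Q_2$ we have $y_3\neq0$, hence $\mu=1$. The local coordinates $y_1,y_2,x_1$ give a point of type $\frac13(1,2,1)$. Over $Q_3$ we have $y_2\neq0$, hence $\mu=\lambda$. The local coordinates $y_1,y_3,x_2$ give a point of type $\frac13(2,1,2)$. All these singularities are terminal.

\emph{Step 3: the canonical class.} By Step 2, $G$ acts freely on $V$ outside finitely many orbits. By adjunction, $-K_Y$ has weight
\[
\Big(\sum w_i+\varepsilon+1-\sum m_i,\ 4+3-6\Big)=(1,1).
\]
Hence $-2K_Y\sim A+B$, which is ample.

\emph{Step 4: the Picard rank.} Over the generic point of $C_i$, the conic \eqref{conic} is $F_jy_j^2+F_ky_k^2=0$, where $\{i,j,k\}=\{1,2,3\}$. By Lemma~\ref{curves}, the restriction of $F_jF_k$ to $C_i$ has a simple zero at a smooth point of $\PP$. So this conic is irreducible over $\CC(C_i)$. Over the generic point of any other curve, the conic is smooth. Lemma~\ref{rank} gives $\rho(Y)=2$.
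\end{proof}

The class $B$ is semiample and is neither ample nor trivial. By Proposition~\ref{fano}, it defines the contraction of a $K_Y$-negative extremal ray.

\section{Examples of non-rigid conic bundles}\label{examples}

In each case, we identify the contraction defined by $B$, and then construct a standard model of $Y\to\PP$. Types of curves always refer to the functions \eqref{phi}.

\subsection{A conic bundle birational to a del Pezzo fibration}\label{exI}

\begin{proof}[Proof of Theorem~\ref{main} for $X_1$]
Take $Y$ as in Case I. For general $t\in\PP^1$, the linear forms $D_1,D_2$ in $x$ are independent, and we complete them to coordinates $D_1,D_2,z$ on $\PP^2$. Write $D_3=c(D_1,D_2,z)$, where $c$ is a cubic form. The fibre of $Y$ over $t$ is
\[
\{y_3^2=c(y_1^2,y_2^2,z)\}\subset\PP(1,1,2,3).
\]
This is a del Pezzo surface of degree $1$. By Proposition~\ref{fano}, $Y\to\PP^1$ is a Mori fibre space.

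By Lemma~\ref{curves}, the quartic $C_2$ and the conic $C_3$ meet transversally in eight points. One of them is $\{a_1=b_1=0\}$, and the other seven form $C_1\cap C_2\cap C_3$. Let $S=S_1\to\PP^2$ be the blowup of these seven points, and let $E$ be the sum of the exceptional curves.

The proper transform of $C_i$ has type $i$. The degrees of the $F_i$ are even, and each $F_i$ vanishes to order $1$ along each exceptional curve, so no other curve has a type. By Lemma~\ref{curves}, the assumptions of Lemma~\ref{diag} hold. We obtain a standard conic bundle $X_1\to S$ that is birational to $Y$, with
\[
K_S\sim-3A+E,\qquad\Delta\sim10A-3E.
\]
Therefore
\[
3K_S+\Delta\sim A,\qquad 10K_S+3\Delta\sim E .
\]
Since $A$ is nef and $(tK_S+\Delta)\cdot A=10-3t$, we have $\tau=10/3$.
\end{proof}

\subsection{A conic bundle birational to a Fano $3$-fold}\label{exII}

\begin{proof}[Proof of Theorem~\ref{main} for $X_2$]
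Take $Y$ as in Case II. The contraction $g\colon Y\to Z$ defined by $B$ is the Stein factorisation of the composition of $Y\to T$ with \eqref{contr}. It is birational and contracts the divisor $R=\{t_0=0\}$. Since $g$ is a $K_Y$-negative extremal contraction, $Z$ is a terminal $\QQ$-factorial Fano $3$-fold with $\rho(Z)=1$. The divisor $R$ has weight $(0,2)$, so $-K_Y\equiv B-\frac12R$ and $g^*(-K_Z)\equiv B$. Hence
\[
-K_Z^3=B^3=4\cdot\frac16=\frac23 .
\]

We now construct the standard model. Let $\widetilde S\to\PP$ be the minimal resolution, with exceptional curves $e$ over $P_2$ and $e_1,e_2$ over $P_3$. Let $\widetilde C_i$ be the proper transform of $C_i$.

By Lemma~\ref{curves}, the curves $\widetilde C_i$ meet $e$ transversally in three distinct points. At $P_3$, the forms $F_2,F_3$ are orbifold coordinates of weights $1,2$. Hence, for a suitable numbering, $\widetilde C_2,e_2,e_1,\widetilde C_3$ form a normal crossing chain over $P_3$, in this order. The orders of vanishing along the exceptional curves are:
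\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{c||c|c|c|c}
&x_1&(F_1,F_2,F_3)&(\varphi_1,\varphi_2,\varphi_3)&\text{type}\\
\hline
e&\frac12&(\frac12,\frac12,\frac12)&(-4,-3,-2)&2\\
e_1&\frac13&(0,\frac13,\frac23)&(-3,-2,-1)&2\\
e_2&\frac23&(0,\frac23,\frac13)&(-6,-4,-3)&3
\end{array}
\]
The curve $\widetilde C_i$ has type $i$. The proper transform $L$ of $\{x_1=0\}$ has no type, because the degrees of the $F_i$ are odd. So the sum of the curves that have a type is
\[
\widetilde\Delta=\widetilde C_1+\widetilde C_2+\widetilde C_3+e+e_1+e_2\ \sim_\QQ\ 21A-\tfrac12e .
\]
The types along the chain over $P_3$ are $2,3,2,3$. The only point where two curves of the same type meet is therefore $e\cap\widetilde C_2$. The only points where $\widetilde\Delta$ fails to have normal crossings are the ordinary triple points $\widetilde C_1\cap\widetilde C_2\cap\widetilde C_3$, and these lie over $\{x_1\neq0\}$.

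Let $\nu\colon S=S_2\to\widetilde S$ be the blowup of all these points. Write $e'$ for the exceptional curve over $e\cap\widetilde C_2$, and $E$ for the sum of the others. The orders of the $\varphi_i$ are $(-4,-2,-2)$ along $e'$, and $(1,1,1)$ along each component of $E$. So none of the new curves has a type.

On $S$, each $\Delta_i$ is smooth and $\Delta$ has normal crossings. Every component of $\Delta$ meets another one: $e$ meets $\widetilde C_1$, $e_1$ meets $e_2$, and the claim for the $\widetilde C_i$ is part 3 of Lemma~\ref{curves}. Lemma~\ref{diag} gives a standard conic bundle $X_2\to S$ that is birational to $Y$, hence to $Z$. We have
\[
K_S=\nu^*K_{\widetilde S}+e'+E,\qquad\Delta=\nu^*\widetilde\Delta-2e'-3E .
\]

Let $H\subset\widetilde S$ be the proper transform of $\{x_3=0\}$. Then
\[
K_{\widetilde S}\sim-6A,\qquad H\sim_\QQ3A-\tfrac12e,\qquad L\sim_\QQ A-\tfrac12e-\tfrac13e_1-\tfrac23e_2 .
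\]
Since the Picard group of $S$ is torsion free, we obtain
\begin{align*}
3K_S+\Delta&\sim\nu^*H+e',\\
10K_S+3\Delta&\sim\nu^*(3L+e_1+2e_2)+4e'+E .
\end{align*}
From $A^2=1/6$ and $e^2=-2$, we find that $H^2=1$, $K_{\widetilde S}\cdot H=-3$ and $\widetilde\Delta\cdot H=10$. The irreducible curve $H$ is thus nef and big, so $3K_S+\Delta$ is big. Finally, $(tK_S+\Delta)\cdot\nu^*H=10-3t$, and hence $\tau=10/3$.
\end{proof}

\begin{rem}
In both examples, $2K_S+\Delta$ is linearly equivalent to the proper transform of $C_1$. By \cite[Theorem A]{CKPZ}, a standard conic bundle over a rational surface with $|2K_S+\Delta|\neq\emptyset$ is irrational. Hence $X_1$, $X_2$ and $Z$ are irrational.
\end{rem}

\subsection{Bounding the degree of the discriminant}

\begin{proof}[Proof of Proposition~\ref{bound}]
Let $d$ be the degree of the discriminant and let $A\subset Y$ be the preimage of a general line. Then $A$ is a smooth surface with a conic bundle over $\PP^1$ that has $d$ singular fibres, so $(K_Y+A)^2\cdot A=8-d$. As $A^3=0$ and $-K_Y\cdot A^2=2$, we get
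\[
K_Y^2\cdot A=12-d .
\]
This number is positive because $-K_Y$ is ample. The classes $A$ and $-K_Y$ are not proportional, so the Hodge index theorem gives the strict inequality
\[
(12-d)^2>(-K_Y\cdot A^2)(-K_Y^3)=2(-K_Y^3).
\]
The basket of $Y$ consists of $n\geq0$ points of type $\frac12(1,1,1)$. Reid's Riemann--Roch formula \cite{YPG} reads
\[
\chi(Y,-K_Y)=\tfrac12(-K_Y^3)+3-\tfrac n4,
\]
so $2(-K_Y^3)$ is a positive integer. Thus $12-d\geq2$.
\end{proof}

\begin{rem}
The $3$-fold $Y$ of Section~\ref{exI} attains this bound. It has seven points of type $\frac12(1,1,1)$, its discriminant has degree $10$, and $-K_Y^3=\frac18(A+B)^3=3/2$. This is also the largest anticanonical degree that the proof allows when $d=10$.
\end{rem}

\begin{thebibliography}{CKPZ26}

\bibitem[BCZ04]{BCZ}
G.~Brown, A.~Corti and F.~Zucconi, \emph{Birational geometry of 3-fold Mori fibre spaces}, The Fano Conference, Univ. Torino, Turin, 2004, 235--275.

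\bibitem[Cat84]{Ca84}
F.~Catanese, \emph{On the moduli spaces of surfaces of general type}, J. Differential Geom. \textbf{19} (1984), 483--515.

\bibitem[CKPZ26]{CKPZ}
L.~F.~Cavenaghi, L.~Katzarkov, D.~Pomerleano and Z.~Zhang, \emph{An atomic approach to Shokurov's conic-bundle conjecture}, arXiv:2610.41174.

\bibitem[Cor95]{Co95}
A.~Corti, \emph{Factoring birational maps of threefolds after Sarkisov}, J. Algebraic Geom. \textbf{4} (1995), 223--254.

\bibitem[Cor00]{Co00}
A.~Corti, \emph{Singularities of linear systems and 3-fold birational geometry}, Explicit birational geometry of 3-folds, London Math. Soc. Lecture Note Ser. \textbf{281}, Cambridge Univ. Press, 2000, 259--312.

\bibitem[KM98]{KM98}
J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Tracts in Math. \textbf{134}, Cambridge Univ. Press, 1998.

\bibitem[Par91]{Pa91}
R.~Pardini, \emph{Abelian covers of algebraic varieties}, J. Reine Angew. Math. \textbf{417} (1991), 191--213.

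\bibitem[Pro18]{Pr18}
Yu.~Prokhorov, \emph{The rationality problem for conic bundles}, Russian Math. Surveys \textbf{73} (2018), 375--456.

\bibitem[Rei87]{YPG}
M.~Reid, \emph{Young person's guide to canonical singularities}, Algebraic geometry, Bowdoin 1985, Proc. Sympos. Pure Math. \textbf{46}, Amer. Math. Soc., 1987, 345--414.

\bibitem[Sar80]{Sa80}
V.~G.~Sarkisov, \emph{Birational automorphisms of conic bundles}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{44} (1980), 918--945.

\bibitem[Sar82]{Sa82}
V.~G.~Sarkisov, \emph{On conic bundle structures}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{46} (1982), 371--408.

\end{thebibliography}

\end{document}
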